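\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\ord}{\mathrm{ord}}
\numberwithin{equation}{section}

\title[Growth of torsion in finite suspensions]{On the growth of torsion in mod $2$ Moore spaces and other finite suspensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma X$ be a finite double suspension whose reduced homology is a nonzero finite $p$-group. We show that the inclusion of the James filtration $J_k(X)$ into $\Omega\Sigma X$ has order $k/\log k$, up to bounded factors. Hence the exponent of $\pi_k(\Sigma X)$ is $O(k/\log k)$, and no such complex attains the linear rate of growth allowed by Barratt's estimate of 1960. The result applies in particular to mod $2$ Moore spaces.
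\end{abstract}

\maketitle

\section{Introduction}

The study of exponents for torsion suspensions goes back to M.~G.~Barratt~\cite{Barratt}. Let $X$ be a suspension such that the identity of $\Sigma X$ has order $p^r$, and let
$$
\iota_k\in [J_k(X),\Omega\Sigma X]
$$
be the inclusion of the $k$-th James filtration. Barratt's theorem, in the form given in~\cite[Theorem 1.3]{GW}, says that the order of $\iota_k$ divides $p^{r+t}$ for $k<p^{t+1}$. Thus the exponent of $\pi_k(\Sigma X)$ grows at most linearly in $k$. As far as we know, this rate has not been improved in general; see~\cite[Appendix A]{BS}.

The conjectures of Barratt and Moore predicted a bound independent of $k$. Such a bound exists for the Moore spaces $P^n(p^r)$ with $p^r>2$~\cite{CMN,Neisendorfer,Theriault}. However, both conjectures have recently been disproved~\cite{HWY,IKMS1,HLWY,IKMS2}. For instance, $P^4(2^r)\wedge\mathbb{C}\mathrm{P}^2$ has no homotopy exponent when $r\geq16$~\cite{HLWY}. For $P^n(2)$ the question is open. R.~Mikhailov and J.~Wu~\cite{MW} obtained the exponent $4$ below four times the connectivity when $4$ divides $n$, but in high dimensions the available estimate is still linear.

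It is therefore natural to ask whether Barratt's rate is the true one for some finite complex. We show that it never is, and we determine the true rate on the single loop space.

\begin{thm}\label{theorem1.1}
Let $X$ be the suspension of a connected finite complex, and suppose that $\tilde H_*(X;\Z)$ is a nonzero finite $p$-group. Let $p^r$ be the order of the identity of $\Sigma X$, and let $d=\dim\tilde H_*(X;\F_p)$. Then, for all sufficiently large $k$,
$$
\frac{k}{3\log_2k+6}\;<\;\ord(\iota_k)\;\leq\; 8p^{2r}\cdot\frac{k}{\log_d k}.
$$
\end{thm}

The space $J_k(X)$ contains the $k$-skeleton of $J(X)\simeq\Omega\Sigma X$, so we obtain the following.

\begin{cor}\label{corollary1.2}
For $X$ as above, the exponent of $\pi_k(\Sigma X)$ is $O(k/\log k)$. In particular, for $n\geq4$ and all large $k$, the exponent of $\pi_k(P^n(2))$ is at most $128\,k/\log_2k$.\hfill$\Box$
\end{cor}

The corollary also covers the counterexamples in~\cite{HLWY,IKMS2}. It does not decide whether $P^n(2)$ has a bounded exponent, and we have not been able to settle that problem. The lower bound in Theorem~\ref{theorem1.1}, which quantifies the known absence of a multiplicative exponent on $\Omega\Sigma X$~\cite{CMN}, shows that a better rate cannot come from the power maps on the single loop space.

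The proof runs as follows. We expand the $p^t$-th power map in the Magnus representation of the Cohen group~\cite{Cohen}. Modulo $p$, the expansion is a sum over sequences of $p^t$ disjoint blocks of coordinates, and it is symmetric in the blocks of any one size. Its lowest term is the sum of all permutations, an obstruction familiar from Cohen's program (compare~\cite{CMW,GW}). We show that the sum of all permutations of $N$ blocks of size $i$ vanishes modulo $p$, as a map of spaces, once $N$ exceeds a fixed multiple of $d^{2i}$. This step uses staircase idempotents of the kind introduced in homotopy theory by J.~Smith~\cite[Appendix C]{Ravenel}, together with a theorem of G.~D.~James on Specht modules. In a surviving term, at least half of the blocks must then have size at least a constant multiple of $t$, which accounts for the logarithm.

Section~\ref{section2} reduces the problem to a congruence in the Magnus algebra. Section~\ref{section3} contains the lemmas on sums of permutations, and Theorem~\ref{theorem1.1} is proved in section~\ref{section4}. In section~\ref{section5} the same argument gives the exponent $8$ for $P^n(2)$ up to about six times the connectivity.

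\section{The power maps on looped suspensions}\label{section2}

Throughout, $X$, $r$ and $d$ are as in Theorem~\ref{theorem1.1}, and $q=p^r$. The universal coefficient theorem gives $d\geq2$.

\subsection{The Cohen groups}
We recall the facts that we need from~\cite{Cohen}; see also~\cite{Milnor} and~\cite[Chapter 1]{Wu2}. Let $A$ be the quotient of the free associative ring $\Z\langle y_1,\ldots,y_k\rangle$ by the monomials with a repeated letter. Then $A=\bigoplus_SA_S$, where $S\subseteq\{1,\ldots,k\}$ and $A_S$ is spanned by the monomials with index set $S$. For $S\neq\emptyset$, let $\Lie_S\subseteq A_S$ be the span of the iterated Lie brackets. The Cohen group $K$ is the subgroup of the units of $A$ generated by the elements $x_i=1+y_i$. It has the following properties.

\begin{enumerate}
\item For $\lambda\in\Lie_S$, the element $1+\lambda$ lies in $K$, and $\lambda\mapsto1+\lambda$ is a homomorphism on $\Lie_S$. For $\mu\in\Lie_{S'}$, the commutator of $1+\lambda$ and $1+\mu$ is $1+[\lambda,\mu]$.
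\item Order the nonempty sets $S$ so that their cardinalities are nondecreasing. Every $g\in K$ can be written as an ordered product
\begin{equation}\label{equation2.1}
g=\prod_S(1+\lambda_S),\qquad \lambda_S\in\Lie_S.
\end{equation}
\item Since $X$ is a suspension, there is a homomorphism
$$e_X\colon K\longrightarrow[X^{\times k},\Omega\Sigma X]$$
sending $x_i$ to the $i$-th projection followed by $X\to\Omega\Sigma X$.
\item The quotient map $X^{\times k}\to J_k(X)$ induces a monomorphism of groups $[J_k(X),\Omega\Sigma X]\to[X^{\times k},\Omega\Sigma X]$. It sends $\iota_k$ to $e_X(\alpha)$, where $\alpha=x_1x_2\cdots x_k$.
\end{enumerate}

Write $y_S$ for the product of the $y_i$, $i\in S$, in increasing order. Then
\begin{equation}\label{equation2.2}
\alpha=1+\Delta,\qquad \Delta=\sum_{S\neq\emptyset}y_S.
\end{equation}

\subsection{The relations imposed by $X$}
A monomial $w=y_{i_1}\cdots y_{i_j}$ in $A_S$ determines a homeomorphism $\pi_w\colon X^{\wedge S}\to X^{\wedge j}$, which lists the coordinates in the order $i_1,\ldots,i_j$. For $S\neq\emptyset$ the space $\Sigma X^{\wedge S}$ is a double suspension, so $w\mapsto\Sigma\pi_w$ extends to a homomorphism of abelian groups
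$$
\pi\colon A_S\longrightarrow[\Sigma X^{\wedge S},\Sigma X^{\wedge j}].
$$
Let $I_S$ be its kernel. Put $I_\emptyset=q\Z$ and $I=\bigoplus_SI_S$. The identity of $\Sigma X^{\wedge S}$ is annihilated by $q$, so $qA\subseteq I$. Moreover $\pi_{ww'}=\pi_w\wedge\pi_{w'}$ for monomials with disjoint index sets. Hence $I$ is a two-sided ideal.

Let $b$ be a bracket monomial that involves each of $j$ variables once, and let $|S|=j$. Substitution defines an additive map $b\colon A_S\to\Lie_S$, given by $y_{i_1}\cdots y_{i_j}\mapsto b(y_{i_1},\ldots,y_{i_j})$.

\begin{lem}\label{lemma2.1}
If $a\in I_S$, then $e_X(1+b(a))=1$.
\end{lem}
\begin{proof}
Let $W_b\colon\Sigma X^{\wedge j}\to\Sigma X$ be adjoint to the iterated Samelson product of shape $b$. For every $a\in A_S$, the class $e_X(1+b(a))$ is the projection $X^{\times k}\to X^{\wedge S}$ followed by the adjoint of $W_b\circ\pi(a)$. Indeed, this holds for monomials by the definition of the Samelson product, and both sides are homomorphisms in $a$. The assertion follows.
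\end{proof}

An element of $K$ that is congruent to $1$ modulo $I$ need not lie in the kernel of $e_X$. The next proposition shows that the discrepancy is bounded independently of $k$.

\begin{prop}\label{proposition2.2}
Let $g\in K$ satisfy $g\equiv1\pmod I$. Then all the $\lambda_S$ in~\eqref{equation2.1} lie in $I$, and $e_X(g)^q=1$.
\end{prop}
\begin{proof}
The component of $g$ in $A_S$ is $\lambda_S$ plus a sum of products of elements $\lambda_{S'}$ with $S'\subsetneq S$. So $\lambda_S\in I$ by induction on $|S|$.

Fix $\lambda=\lambda_S$ and $i\notin S$. Let $b=[z_1,[z_2,\ldots,[z_{j},z_{j+1}]\ldots]]$ with $j=|S|$. Since $\lambda$ is a Lie element, the operator $\mathrm{ad}(\lambda)$ is obtained from the polynomial $\lambda$ by replacing each $y_s$ with $\mathrm{ad}(y_s)$. Thus
$$
[\lambda,y_i]=b(\lambda y_i).
$$
Since $\lambda y_i\in I$, Lemma~\ref{lemma2.1} shows that $e_X(1+\lambda)$ commutes with $e_X(x_i)$. For $i\in S$ the two elements already commute in $K$. Therefore each $e_X(1+\lambda_S)$ is central in $e_X(K)$, and
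$$
e_X(g)^q=\prod_Se_X(1+q\lambda_S).
$$
Each $\lambda_S$ is an integral combination of bracket monomials, and $qA\subseteq I$. So every factor is trivial by Lemma~\ref{lemma2.1}.
\end{proof}

\section{Some lemmas on sums of permutations}\label{section3}

Let $\Sym_N$ be the symmetric group and let $\nu_N=\sum_{\sigma\in\Sym_N}\sigma$. Let $Z=X^{\wedge i}$ and $D=\dim\tilde H_*(Z;\F_p)=d^i$. Permuting the factors gives an additive map
$$
\rho\colon\Z[\Sym_N]\longrightarrow[\Sigma Z^{\wedge N},\Sigma Z^{\wedge N}].
$$
Since $Z^{\wedge N}$ is itself a suspension, every class in the image of $\rho$ is the suspension of a self-map of $Z^{\wedge N}$. Composition of such classes is bilinear, so $\rho$ is a ring homomorphism onto its image. It annihilates $q$, and hence extends to $\Z_{(p)}[\Sym_N]$.

It is easy to see that $\nu_N$ acts trivially on mod $p$ homology for large $N$. We need a relation between maps of spaces, and we obtain it by placing $\nu_N$ in an ideal generated by an idempotent.

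\begin{lem}\label{lemma3.1}
Let $f\in\Z_{(p)}[\Sym_N]$ be an idempotent which acts as zero on $\tilde H_*(Z^{\wedge N};\F_p)$. Then $\rho(f)=0$.
\end{lem}
\begin{proof}
The space $\Sigma Z^{\wedge N}$ is simply connected, and its reduced integral homology is a finite $p$-group. The map $\rho(1-f)$ induces the identity on mod $p$ homology, so it is a homotopy equivalence. Being idempotent, it is homotopic to the identity.
\end{proof}

For a partition $\mu$, let $S^\mu$ be the Specht module over $\F_p$ and $\chi^\mu$ the corresponding ordinary irreducible character. We use the following theorem of James~\cite[Theorem 24.4]{James}: the module $S^\mu$ has a trivial submodule if and only if, for every $s$, the integer $\mu_s+1$ is divisible by the least power of $p$ greater than $\mu_{s+1}$. In particular, this holds for every rectangle with rows of length $p^a-1$.

\begin{lem}\label{lemma3.2}
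If $N\geq9p^2D^2$, then there is $u\in\Z[\Sym_N]$ with $\rho(\nu_N-pu)=0$.
\end{lem}
\begin{proof}
Put $\ell=2D+1$, and let $p^a$ be the least power of $p$ greater than $(p-1)\ell$. Consider the two partitions with $\ell$ rows
$$
\kappa=\big((p-1)\ell,\,(p-1)(\ell-1),\,\ldots,\,p-1\big),\qquad
\mu=(p^a-1,\ldots,p^a-1).
$$
Then $\kappa\subseteq\mu$ and $|\mu|\leq p(p-1)\ell^2\leq9p^2D^2$. Since $\nu_N$ is a multiple of $\nu_{|\mu|}$ in $\Z[\Sym_N]$, it suffices to prove the assertion for $N=|\mu|$. Let $\mathfrak a\subseteq\F_p[\Sym_N]$ be the image of $\ker\rho$. It is a two-sided ideal, and we have to show that it contains $\nu_N$.

Consider a row of $\kappa$ of length $(p-1)m$. Its box in column $(p-1)(s-1)+v$, where $1\leq s\leq m$ and $1\leq v\leq p-1$, has hook length $p(m-s+1)-v$. So all hook lengths of $\kappa$ are prime to $p$. By the hook formula, the idempotent
$$
f=\frac{\chi^\kappa(1)}{|\kappa|!}\sum_{\sigma\in\Sym_{|\kappa|}}\chi^\kappa(\sigma^{-1})\,\sigma
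$$
lies in $\Z_{(p)}[\Sym_{|\kappa|}]\subseteq\Z_{(p)}[\Sym_N]$.

We first check that $f\in\mathfrak a$. Lift $\tilde H_*(Z;\F_p)$ to a graded free $\Z_{(p)}$-module $U$ of rank $D$. With the Koszul signs, $U^{\otimes|\kappa|}$ is a sum of modules induced from Young subgroups with at most $D$ factors, each factor acting by the trivial or the sign character. By Pieri's rules, the diagram of each rational constituent is a union of at most $D$ horizontal or vertical strips. Such a strip contains at most one box of the main diagonal. The diagram of $\kappa$ has at least $D+1$ diagonal boxes, because $\kappa_{D+1}=(p-1)(D+1)$. Hence $f$ annihilates $U^{\otimes|\kappa|}$, and so it annihilates $\tilde H_*(Z^{\wedge N};\F_p)$. By Lemma~\ref{lemma3.1}, $f\in\mathfrak a$.

Let $P$ be the projective cover of the trivial $\F_p[\Sym_N]$-module, realized as a left ideal of the group algebra. Let $\tilde P$ be its projective lift to the $p$-adic integers. By James's theorem, the trivial module is a composition factor of $S^\mu$. By Brauer reciprocity, $\chi^\mu$ occurs in the character of $\tilde P$. Since $\kappa\subseteq\mu$, the branching rule gives $f\tilde P\neq0$. As $f$ is idempotent, $f\tilde P$ is a direct summand of the lattice $\tilde P$, and so $fP\neq0$.

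It follows that $\mathfrak a\cap P$ is a nonzero submodule of $P$. The socle of $P$ is simple and trivial, so it is contained in $\mathfrak a$. The only trivial submodule of $\F_p[\Sym_N]$ is spanned by $\nu_N$. Thus $\nu_N\in\mathfrak a$.
\end{proof}

\begin{lem}\label{lemma3.3}
Let $j$ and $m$ be positive integers such that
$$
m\geq24p^2d^{2j}\qquad\text{and}\qquad k<\frac{(j+1)m}{2}.
$$
Then $\Delta^m\in pA+I$.
\end{lem}
\begin{proof}
By~\eqref{equation2.2},
$$
\Delta^m=\sum y_{S_1}y_{S_2}\cdots y_{S_m},
$$
where the sum runs over all sequences of pairwise disjoint nonempty subsets of $\{1,\ldots,k\}$. We treat separately the terms with a given sequence of sizes $(|S_1|,\ldots,|S_m|)$.

The sizes add up to at most $k$, so fewer than $m/2$ of them exceed $j$. On the other hand, since $d\geq2$,
$$
\sum_{i=1}^j9p^2d^{2i}\leq12p^2d^{2j}\leq\frac m2.
$$
Hence some size $i\leq j$ occurs in $N\geq9p^2d^{2i}$ positions. The group $\Sym_N$ acts freely on our terms by permuting the blocks in these positions. The sum over the orbit of a term $w$ is $\nu_N\cdot w$.

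Let $S$ be the index set of $w$, and put $Z=X^{\wedge i}$. Up to fixed permutations of the coordinates of the source and target, we have
$$
\pi(c\cdot w)=\rho(c)\wedge\mathrm{id}_{X^{\wedge(|S|-iN)}}\qquad\text{for all }c\in\Z[\Sym_N].
$$
With $u$ as in Lemma~\ref{lemma3.2}, it follows that $\nu_N\cdot w-p\,(u\cdot w)\in I$. So every orbit sum lies in $pA+I$.
\end{proof}

\section{Proof of Theorem~\ref{theorem1.1}}\label{section4}

We prove the two inequalities in more precise forms.

\begin{thm}\label{theorem4.1}
Let $j\geq1$, and suppose that $p^t\geq24p^2d^{2j}$. Then the power map $p^{t+2r-1}\colon\Omega\Sigma X\to\Omega\Sigma X$ is null homotopic on $J_k(X)$ for all $k<(j+1)p^t/2$.
\end{thm}
\begin{proof}
We have $\alpha^{p^t}\equiv1+\Delta^{p^t}\pmod{pA}$. By Lemma~\ref{lemma3.3}, the image of $\alpha^{p^t}$ in $A/I$ has the form $1+pa$. For $i\geq1$, the $p$-th power of an element of $1+p^iA$ lies in $1+p^{i+1}A$. Since $p^rA\subseteq I$, we get
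$$
\alpha^{p^{t+r-1}}\equiv1\pmod I.
$$
By Proposition~\ref{proposition2.2}, $e_X(\alpha)^{p^{t+2r-1}}=1$. Property (4) of the Cohen groups now gives $\iota_k^{p^{t+2r-1}}=1$.
\end{proof}

\begin{prop}\label{proposition4.2}
Let $m$ be a power of $p$. If $k\geq m(3\log_2m+6)$, then $\iota_k^m\neq1$.
\end{prop}
\begin{proof}
Let $V=\tilde H_*(X;\F_p)$. By the Bott--Samelson theorem, $H_*(\Omega\Sigma X;\F_p)$ is the tensor algebra $T(V)$. The elements of $V$ are primitive because $X$ is a suspension. The homology of $J_k(X)$ is the subcoalgebra $T_{\leq k}(V)$ of tensors of length at most $k$.

Passing to homology sends products in $[J_k(X),\Omega\Sigma X]$ to convolution products in $\mathrm{Hom}(T_{\leq k}(V),T(V))$. The class $\iota_k$ goes to $1+\delta$, where $\delta$ is zero on $1$ and is the inclusion on tensors of positive length. So $\iota_k^m$ goes to $1+\delta^{*m}$. If $u_1,\ldots,u_m$ are homogeneous primitives of total length at most $k$, then
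\begin{equation}\label{equation4.1}
\delta^{*m}(u_1\cdots u_m)=\sum_{\sigma\in\Sym_m}\pm\,u_{\sigma(1)}\cdots u_{\sigma(m)}.
\end{equation}
If the $u_i$ are linearly independent and all have the same length, the terms on the right are linearly independent. It remains to find such $u_i$.

Choose linearly independent homogeneous elements $a,b\in V$, and form the graded brackets $z_0=b$, $z_1=[a,b]$ and $z_2=[a,[a,b]]$. In the lexicographic order with $a>b$, their leading monomials are $b$, $ab$ and $aab$. Distinct words in the $z_i$ thus have distinct leading monomials, and so they are linearly independent.

Let $h=\lceil\log_2m\rceil$, and consider the primitives
$$
[\ldots[[z_2,z_{i_1}],z_{i_2}],\ldots,z_{i_{2h}}],
$$
where $h$ of the indices $i_s$ are $0$ and the other $h$ are $1$. The only word beginning with $z_2$ in the expansion of such a bracket is $z_2z_{i_1}\cdots z_{i_{2h}}$, so these primitives are linearly independent. Each has length $3h+3$ in $T(V)$, and there are $\binom{2h}{h}\geq2^h\geq m$ of them. Since $m(3h+3)\leq k$, formula~\eqref{equation4.1} gives $\delta^{*m}\neq0$.
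\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem1.1}]
Let $j=\lfloor\frac14\log_dk\rfloor$, and let $p^t$ be the least power of $p$ greater than $2k/(j+1)$. For large $k$ we have $j\geq1$ and
$$
p^t\geq24p^2\sqrt k\geq24p^2d^{2j}.
$$
By Theorem~\ref{theorem4.1}, the order of $\iota_k$ divides
$$
p^{t+2r-1}\leq p^{2r}\cdot\frac{2k}{j+1}\leq8p^{2r}\cdot\frac{k}{\log_dk}.
$$
In particular $m=\ord(\iota_k)$ is a power of $p$, and $m\leq k$ for large $k$. Proposition~\ref{proposition4.2} then gives $k<m(3\log_2m+6)\leq m(3\log_2k+6)$, which is the lower bound.
\end{proof}

\section{The $8$-th power map on $\Omega P^n(2)$}\label{section5}

Let $X=P^{n-1}(2)$ with $n\geq4$, so that $q=4$. Barratt's estimate gives $\iota_3^8=1$. For this space a sum of permutations vanishes much earlier than Lemma~\ref{lemma3.2} predicts, and the range can be extended. Compare~\cite[Proposition 1.4]{GW}.

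\begin{lem}\label{lemma5.1}
The element $2\nu_3$ acts as zero on $\Sigma X^{\wedge3}$.
\end{lem}
\begin{proof}
The cells of $\Sigma X^{\wedge3}$ lie in dimensions $3n-5$ to $3n-2$, so we may work stably. We omit suspensions and write $M$ for the mod $2$ Moore spectrum. Let $\tau$ be a transposition and $c$ a $3$-cycle. Then $\nu_3=3(1+\tau)\varepsilon$, where $\varepsilon=(1+c+c^2)/3$. The idempotent $\varepsilon$ splits off the summand $M\wedge C\eta$ of $M^{\wedge3}$~\cite{Wu1}.

Twice the identity of $M$ is the composite of the pinch map, $\eta$ and the inclusion of the bottom cell. The map $\eta\wedge\mathrm{id}_{C\eta}$ factors through the bottom cell of $C\eta$, since its projection to the top cell is null. Hence twice the identity of $M\wedge C\eta$ factors through the bottom cell. Finally $1+\tau$ annihilates the bottom homotopy group $\Z/2$ of $M^{\wedge3}$, and the lemma follows.
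\end{proof}

\begin{prop}\label{proposition5.2}
Let $n\geq4$. The $8$-th power map on $\Omega P^n(2)$ is null homotopic on $J_5(P^{n-1}(2))$. Hence $8\cdot\pi_i(P^n(2))=0$ for $i\leq6n-12$.
\end{prop}
\begin{proof}
Take $k=5$. Then $\alpha^8\equiv1+2\Delta^4\pmod{4A}$. Each term of $\Delta^4$ has at least three blocks of size one. Lemma~\ref{lemma5.1} and the orbit argument in Lemma~\ref{lemma3.3} give $2\Delta^4\in I$. Write $\alpha^8=\prod_S(1+\lambda_S)$ as in~\eqref{equation2.1}. By Proposition~\ref{proposition2.2}, every $\lambda_S$ lies in $I$. We show that $e_X(1+\lambda_S)=1$ for each $S$.

Let $b$ be the left-normed bracket of length $|S|$, and fix $s\in S$. Then $\lambda_S=b(\lambda'_S)$, where $\lambda'_S$ is the sum of those terms of $\lambda_S$ that begin with $y_s$. If $|S|\leq3$, then $\lambda_S'\in4A\subseteq I$. If $|S|=4$, then $\lambda_S$ is congruent modulo $4$ to twice the sum of all monomials in $A_S$, so $\lambda'_S\in I$ by Lemma~\ref{lemma5.1}. In both cases Lemma~\ref{lemma2.1} applies. If $|S|=5$, then $5\lambda_S=b(\lambda_S)$ by the Dynkin--Specht--Wever identity. By Lemma~\ref{lemma2.1}, the order of $e_X(1+\lambda_S)$ then divides both $5$ and $4$.

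Thus $\iota_5^8=1$. The second assertion follows because $J_5(X)$ contains the $(6n-13)$-skeleton of $J(X)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Barratt} M. G. Barratt, \emph{Spaces of finite characteristic}, Quart. J. Math. Oxford (2) \textbf{11} (1960), 124--136.

\bibitem{BS} R. Burklund and A. Senger, \emph{How big are the stable homotopy groups of spheres?}, arXiv:2203.00670.

\bibitem{Cohen} F. R. Cohen, \emph{On combinatorial group theory in homotopy}, Contemp. Math. \textbf{188} (1995), 57--63.

\bibitem{CMW} F. R. Cohen, R. Mikhailov and J. Wu, \emph{A combinatorial approach to the exponents of Moore spaces}, arXiv:1506.00948.

\bibitem{CMN} F. R. Cohen, J. C. Moore and J. A. Neisendorfer, \emph{Exponents in homotopy theory}, Ann. of Math. Stud. \textbf{113} (1987), 3--34.

\bibitem{GW} J. Grbi\'c and J. Wu, \emph{Applications of combinatorial groups to Hopf invariant and the exponent problem}, Algebr. Geom. Topol. \textbf{6} (2006), 2229--2255.

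\bibitem{HLWY} R. Huang, P. Li, J. Wu and J. Yang, \emph{Counterexamples to Moore's conjecture at every prime}, arXiv:2612.21217.

\bibitem{HWY} R. Huang, J. Wu and J. Yang, \emph{Counterexamples to the Barratt conjecture at the prime two}, arXiv:2612.20061.

\bibitem{IKMS1} V. Ionin, A. Kuzminskiy, R. Mikhailov and A. Semidetnov, \emph{A counterexample to Barratt's conjecture}, arXiv:2612.20276.

\bibitem{IKMS2} V. Ionin, A. Kuzminskiy, R. Mikhailov and A. Semidetnov, \emph{A counterexample to Moore's conjecture}, arXiv:2612.21622.

\bibitem{James} G. D. James, \emph{The representation theory of the symmetric groups}, Lecture Notes in Math. \textbf{682}, Springer, 1978.

\bibitem{MW} R. Mikhailov and J. Wu, \emph{On the metastable homotopy of mod $2$ Moore spaces}, arXiv:1506.00945.

\bibitem{Milnor} J. Milnor, \emph{Link groups}, Ann. of Math. (2) \textbf{59} (1954), 177--195.

\bibitem{Neisendorfer} J. A. Neisendorfer, \emph{The exponent of a Moore space}, Ann. of Math. Stud. \textbf{113} (1987), 35--71.

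\bibitem{Ravenel} D. C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Stud. \textbf{128}, Princeton Univ. Press, 1992.

\bibitem{Theriault} S. D. Theriault, \emph{Homotopy exponents of mod $2^r$ Moore spaces}, Topology \textbf{47} (2008), 369--398.

\bibitem{Wu1} J. Wu, \emph{Homotopy theory of the suspensions of the projective plane}, Mem. Amer. Math. Soc. \textbf{162} (2003), no.~769.

\bibitem{Wu2} J. Wu, \emph{On maps from loop suspensions to loop spaces and the shuffle relations on the Cohen groups}, Mem. Amer. Math. Soc. \textbf{180} (2006), no.~851.

\end{thebibliography}

\end{document}
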